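\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Norine's antipodal-colouring theorem by double counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Norine conjectured, and Wu and Yang proved, that if the edges of the
hypercube are coloured red and blue so that antipodal edges have opposite
colours, then some vertex is joined to its antipode by a monochromatic
path. We give a self-contained proof consisting of one double count and
one involution. It uses no topology, linear algebra or convexity. The same
double count shows that an arbitrary red--blue colouring has a path between
antipodal vertices with at most two colour changes. The previous bound was
$O(\sqrt n)$ in dimension $n$.
\end{abstract}

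\maketitle

\section{Introduction}

The hypercube $Q_n$ is the graph on $\{-1,1\}^n$ in which two vertices are
adjacent when they differ in exactly one coordinate. The \emph{antipode} of
a vertex $x$ is $-x$, and the antipode of an edge $\{x,y\}$ is
$\{-x,-y\}$. We give a new proof of the following theorem.

\begin{theorem}[Wu and Yang \cite{WY}]\label{thm:norine}
Let $n\ge2$, and colour the edges of $Q_n$ red and blue so that antipodal
edges have opposite colours. Then some vertex is joined to its antipode by
a monochromatic path.
\end{theorem}

\subsection*{Previous proofs}
Norine \cite{Norine} conjectured Theorem~\ref{thm:norine} in 2008. It was
verified for $n\le8$ in \cite{FS,WW,FrS,KPSS}, and for special classes of
colourings in \cite{FS,Dz}. Wu and Yang proved it in July 2026, using
polyhedral chains on a sphere and a chain-level Borsuk--Ulam theorem.

The simplest earlier proof we know of is that of Djaljapayan \cite{Dj}, from
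November 2026. Like Wu and Yang's, it enlarges the cube and attaches a
vector $e_a-e_b$ to each vertex. It then chooses a generic flag of
subspaces and counts, one dimension at a time, the paths whose convex hulls
meet these subspaces away from the origin. Besides the genericity argument,
it needs a rank bound, two lemmas of convex geometry and two counting
identities for faces.

\subsection*{What is new}
Our proof has two steps, both carried out in the graph $Q_n$ itself.
\begin{enumerate}
\item A double count shows that, for any labelling of the vertices in which
antipodes have opposite nonzero labels, an odd number of paths realize some
sequence of distinct labels containing an opposite pair
(Section~\ref{sec:count}).
\item We label $x$ by the red components of $x$ and $-x$. Swapping
consecutive steps of the paths rearranges the sequence, keeping the count
odd, until it contains a label whose two components are equal
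(Section~\ref{sec:norine}).
\end{enumerate}
The second step is the main new ingredient. It makes the whole geometric
part of the earlier proofs unnecessary: there are no vectors, rank bound,
generic choices or convex hulls. The first step is a single count, which
replaces the passage through all dimensions. No outside result is used.

The double count also gives a new theorem in a few lines
(Section~\ref{sec:two}).

\begin{theorem}\label{thm:two}
Let $n\ge1$. In every red--blue colouring of the edges of $Q_n$, some
vertex is joined to its antipode by a path with at most two colour changes.
\end{theorem}

Feder and Subi \cite{FS} conjectured that one change suffices. After the
linear bounds of \cite{LL,Dv,KPSS}, the best previous bound we know of is
Hollom's $(\pi/2+o(1))\sqrt n$ \cite{Hollom}. Hollom's path is a geodesic,
whereas ours need not be. We do not settle the Feder--Subi conjecture.

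\subsection*{Sources of the ideas}
The labelling by pairs of components appears in \cite{Dz,WY,Dj}, and
monotone paths are used in \cite{WY,Dj}. Lemma~\ref{lem:count} is a variant
of the Tucker--Fan lemma. Its proof adapts Ky Fan's count of alternating
labels \cite{Fan} (see also \cite{PS}), with facets in the role of Scarf's
slack vectors \cite{Scarf}. Alternating words are also used in \cite{Dj},
to select faces. The corner flip in Section~\ref{sec:norine} is a mod $2$
form of an observation behind the K\"unneth formula for path homology
\cite[Section~7]{GLMY}.

\section{The double count}\label{sec:count}

A path $v_0,\dots,v_k$ in $Q_n$ is \emph{monotone} if each step changes a
coordinate from $-1$ to $1$. We allow $k=0$.

\begin{lemma}\label{lem:count}
Let $n\ge2$, and give each vertex $x$ of $Q_n$ a nonzero integer label
$\lambda(x)$, with $\lambda(-x)=-\lambda(x)$. Then there are vertices $y,z$
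and a sequence $W$ of distinct labels, two of which sum to zero, such that
the number of monotone paths from $y$ to $z$ with label sequence $W$ is odd.
\end{lemma}

\begin{proof}
Multiplying $\lambda$ by $n+1$, we may assume that $|\lambda(x)|>n$ for all
$x$. For $1\le j\le n$ and $\varepsilon=\pm1$, give the \emph{facet}
$\{x:x_j=\varepsilon\}$ the label $\varepsilon j$.

The \emph{room} of a monotone path $v_0,\dots,v_k$ is the set consisting of
its $k+1$ vertices and the $n-k$ facets that contain the whole path. So
every room has $n+1$ elements. A \emph{door} is an $n$-element subset of a
room whose labels are
\[
 +m_1,\ -m_2,\ +m_3,\ \dots,\ (-1)^{n-1}m_n
 \qquad\text{for some }0<m_1<m_2<\dots<m_n.
\]
We count the pairs $(D,R)$ in which $D$ is a door contained in a room $R$.

\smallskip
\emph{Counting by doors.} Let $D$ be obtained by deleting one element from
the room of $v_0,\dots,v_k$. There are three cases.
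\begin{itemize}
\item[(a)] $k=0$ and $v_0$ was deleted. Then $D$ consists of the $n$ facets
through $v_0$, so it lies in no other room. Exactly one such $D$ is a door,
namely the one with $v_0=(1,-1,1,\dots)$.

\item[(b)] A vertex $v_i$ with $0<i<k$ was deleted. Then $D$ lies in exactly
two rooms, given by the two orders of the steps from $v_{i-1}$ to $v_{i+1}$.

\item[(c)] A facet was deleted, or $k\ge1$ and an end vertex was deleted.
Then $D$ consists of the vertices of a monotone path $P$ and all but one of
the facets containing $P$. Let $\{x:x_j=\varepsilon\}$ be the missing
facet. Again $D$ lies in exactly two rooms: that of $P$, and that of $P$
extended by a step in coordinate $j$ (at its end if $\varepsilon=-1$, at
its start if $\varepsilon=1$).
\end{itemize}
Hence the number of pairs $(D,R)$ is odd.

\smallskip
\emph{Counting by rooms.} There are three kinds of room $R$.
\begin{itemize}
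\item[(i)] Two elements of $R$ have the same label. A door in $R$ must omit
one of them, and both omissions leave the same labels. So $R$ has $0$ or
$2$ doors.

\item[(ii)] The labels of $R$ have distinct absolute values. If $R$ is the
room of $v_0,\dots,v_k$, pair it with the room $-R$ of $-v_k,\dots,-v_0$.
This room has the negated labels, so $-R\ne R$. List the signs of the
labels of $R$ in increasing order of absolute value. The doors of $R$ and
$-R$ correspond to the ways of deleting one sign so that the others
alternate, starting with $+$ for $R$ and with $-$ for $-R$. If the list
itself alternates, exactly the two end deletions work. Otherwise it has two
equal neighbours; one of these must be deleted, and both deletions give the
same result. So $R$ and $-R$ have $0$ or $2$ doors in total.

\item[(iii)] The labels of $R$ are distinct, but two of them sum to zero.
The facet labels of a room have distinct absolute values, all at most $n$.
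So these are exactly the rooms of the paths whose vertex labels are
distinct and include two that sum to zero.
\end{itemize}
Thus the rooms of kind (iii) contribute an odd number of pairs. Group these
rooms by the end vertices and the label sequence of their paths. The end
vertices determine the facets, so the rooms in a group have the same labels,
and hence equally many doors. Therefore some group has odd size.
\end{proof}

\section{Proof of Theorem~\ref{thm:norine}}\label{sec:norine}

Let $r(x)$ be the component of $x$ in the spanning subgraph of red edges.
Take a chessboard whose rows and columns are both indexed by these
components, and place each vertex $x$ in the cell $(r(x),r(-x))$. Every
edge is red or has a red antipode, so
\begin{equation}\label{eq:rook}
 \text{the cells of adjacent vertices share a row or a column.}
\end{equation}
A vertex in a diagonal cell $(a,a)$ is joined to its antipode by a red
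path. Suppose, for a contradiction, that there is no such vertex.

Call a sequence of cells a \emph{rook walk} if each move changes either the
row or the column, but not both. Number the off-diagonal cells by distinct
nonzero integers so that $(a,b)$ and $(b,a)$ always get opposite numbers,
and label each vertex by the number of its cell. By Lemma~\ref{lem:count}
and \eqref{eq:rook}, there are vertices $y,z$ and a rook walk $W_0$,
visiting two cells $(a,b)$ and $(b,a)$, for which $N(W_0)$ is odd. Here
$N(W)$ denotes the number of monotone paths from $y$ to $z$ with cell
sequence $W$.

Suppose that two rook walks $W,W'$ differ only by a \emph{corner flip}:
\[
 \begin{aligned}
 W&=\ \dots,\ (c,d),\ (c',d),\ (c',d'),\ \dots\\
 W'&=\ \dots,\ (c,d),\ (c,d'),\ (c',d'),\ \dots
 \end{aligned}
 \qquad\quad(c\ne c',\ d\ne d').
\]
In a path counted by $N(W)+N(W')$, swap the order of the two coordinate
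changes at this position. The result is a monotone path from $y$ to $z$ in
which only the middle vertex has changed. By \eqref{eq:rook}, the cell of
the new vertex shares a row or column with each of $(c,d)$ and $(c',d')$,
so it is $(c',d)$ or $(c,d')$. The swap is therefore an involution without
fixed points on the paths counted by $N(W)+N(W')$. Hence
\[
 N(W)\equiv N(W')\pmod 2.
\]

A flip exchanges a row change with a neighbouring column change, and
preserves both the sequence of rows visited and the sequence of columns
visited. By repeated flips we can therefore interleave the row changes of
$W_0$ with its column changes in any way we like. Now $W_0$ visits both row
$a$ and column $a$. Make its row changes until row $a$ is reached, then its
column changes until column $a$ is reached, and then the remaining changes.
The resulting rook walk $W_1$ visits $(a,a)$. Since $N(W_1)$ is odd, some
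path has cell sequence $W_1$. So some vertex lies in the cell $(a,a)$, a
contradiction. \qed

\section{Proof of Theorem~\ref{thm:two}}\label{sec:two}

Number the components of the spanning subgraph of blue edges $1,2,\dots$,
and let $\beta(x)$ be the number of the component of $x$. An edge whose
ends have different values of $\beta$ is red. Label the vertices of
$Q_{n+1}$ by
\[
 \lambda(x,1)=\beta(x),\qquad \lambda(x,-1)=-\beta(-x)
 \qquad(x\in\{-1,1\}^n).
\]
Antipodes have opposite labels. So Lemma~\ref{lem:count} gives a monotone
path with distinct labels that passes through vertices $(u,-1)$ and $(w,1)$
with $\beta(-u)=\beta(w)$. Between these it changes the last coordinate
exactly once, say from $(x,-1)$ to $(x,1)$.

Since the labels are distinct, the part from $(x,1)$ to $(w,1)$ projects to
a red path from $x$ to $w$. For the same reason, the antipodal image of the
part from $(u,-1)$ to $(x,-1)$ projects to a red path from $-u$ to $-x$.
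Finally, $w$ and $-u$ lie in the same blue component. We obtain a walk
\[
 x\ \xrightarrow{\ \text{red}\ }\ w\ \xrightarrow{\ \text{blue}\ }\ -u
 \ \xrightarrow{\ \text{red}\ }\ -x,
\]
in which some parts may be empty. Deleting closed subwalks leaves a path
from $x$ to $-x$ with at most two colour changes. \qed

\end{document}
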